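# Simple Mechanisms for Selling Many Items under Risk Aversion

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the sale of $m$ heterogeneous items when the seller and the buyers have arbitrary concave utilities for money, valuations are subadditive over independent items, and the seller never pays a buyer. For one buyer, we show that the better of two simple mechanisms achieves a constant fraction of the seller's optimal expected utility. One posts a price for the grand bundle, and the other offers lottery tickets for single items. To our knowledge, no such guarantee was known under general risk aversion, even for an additive buyer.

In the second part, we determine how well sequential versions of these mechanisms do with $n$ buyers. The approximation factor is constant for every seller utility if the buyers are risk neutral, are capacitated, or have constant absolute risk aversion. For arbitrary concave utilities the worst-case factor is $\Theta(1+\log\min\{n,m\})$.

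## 1 Introduction

Consider a seller with $m$ items and a buyer whose valuation is drawn from a known distribution. The optimal mechanism can be very complicated, but simple mechanisms come within a constant factor of it when the items are independent. This was shown for an additive buyer [HN17, LY13, BILW20], for a subadditive buyer [RW18], and eventually for many subadditive buyers [CZ17, DKL20, CC23, CCW23].

All of these results assume that everyone is risk neutral. The standard model of risk aversion gives each participant a concave utility for money [Mat83, MR84]. Under this model, approximately optimal mechanisms are known mainly for copies of a single good [SY10, BCK12, FHH13, FHL23]. We ask whether simple mechanisms remain approximately optimal for heterogeneous items.

A *ticket* is a lottery that either sells one specified item, at a possibly random price, or does nothing.

**Informal Theorem 1.** *Let the seller and a single buyer have arbitrary concave utilities, and let the valuation be subadditive over independent items. Then pricing the grand bundle, or letting the buyer choose one ticket from a menu, achieves a constant fraction of the seller's optimal expected utility.*

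The benchmark may use any lotteries over bundles and nonnegative payments, including payments by a buyer who receives nothing. We assume no regularity of the distributions. The theorem covers, among others:

- **Constant absolute risk aversion (CARA):** $u(z)=1-e^{-Az}$.
- **Capacitated utilities** [FHH13]: $u(z)=\min\{z,\Gamma\}$.
- **Power or logarithmic utility for gains,** with any concave extension to losses.
- **A risk-averse seller** facing any of these buyers, or a risk-neutral one.

### 1.1 Challenges of Risk Aversion

A posted price works the same way whatever the buyer's attitude to risk. The difficulty is that the benchmark grows. A seller can make low reports risky and then charge high types for certainty, and this can earn unboundedly more than any posted price, even with one item [FHH13]. The risk-neutral upper bounds on revenue are therefore false here.

The usual route from many items to one also fails. The marginal mechanism of [HN17, CH13] replaces all items but one by cash rebates. For subadditive valuations this preserves incentives only approximately, and Rubinstein and Weinberg [RW18] repair them by discounting prices. In our model rebates can make payments negative, which is forbidden. Discounts have wealth effects, so they may reverse the buyer's ranking of two lotteries. Finally, a small error in money need not be small in utility, because $u$ may be arbitrarily steep near zero.

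### 1.2 Techniques

We use the core-tail decomposition of Li and Yao [LY13]. The main new step is a marginal mechanism lemma that holds for every concave utility.

**Measuring rents in probability.** We divide the utility of a buyer with value $a$ by $u(a)$. Charging her a price then forces the seller to leave a *rent* to higher values, measured in units of winning probability. We show that any schedule of prices whose total rent is bounded can be implemented by tickets, up to a constant factor.

**Bounding the tail's contribution.** Fix the buyer's information about all items but one, and suppose those items are worth $B$. We cap prices at half the value $a$ of the remaining item. The other items then distort the rent by only $O(B/a)$, plus a term that telescopes. Along types whose payments double, these errors form a geometric series. They can therefore be paid for with a constant amount of probability, and no cash is needed.

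**Bounding the core's contribution.** Low values are handled by the concentration inequality of Schechtman [Sch99], as in [RW18].

### 1.3 Many Buyers

With several buyers, we approach them in turn. Each is offered either tickets, or one bundle of her choice from a list at a single price.

**Informal Theorem 2.** *For every concave seller utility, these mechanisms are a constant approximation when each buyer is risk neutral, capacitated or CARA. For arbitrary concave buyer utilities they are an $O(1+\log\min\{n,m\})$-approximation, and this is tight.*

The logarithmic loss has no risk-neutral counterpart. One source of it is that an optimal auction can use cheap items as consolation prizes, in place of the subsidies it may not pay. This alone causes a gap of $\Omega(\log n/\log\log n)$ with unit-demand buyers.

### 1.4 Discussion, Related Work and Open Problems

Matthews [Mat83] and Maskin and Riley [MR84] characterize optimal single-item auctions for symmetric risk-averse buyers. The work closest to ours is the following.

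- Bhalgat, Chakraborty and Khanna [BCK12] allow concave utilities on both sides. For identical units, they approximate the best ex post individually rational mechanism without subsidies. For heterogeneous items, they treat unit-demand buyers and compare only with deterministic dominant-strategy mechanisms. We compare with all Bayesian mechanisms without subsidies, for subadditive buyers.
- Sundararajan and Yan [SY10] study risk-averse sellers of identical units and list more combinatorial settings as an open direction. Their mechanisms do not depend on the seller's utility, and they need regular distributions. Ours use that utility and allow irregular distributions.
- Fu, Hartline and Hoy [FHH13] give simple approximately optimal auctions for single-parameter capacitated buyers. They point out that their approach relies on this utility and on ex post individual rationality. Our upper bound on the optimum needs neither.
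- Feng, Hartline and Li [FHL23] sell identical units to buyers with private risk attitudes, with constant guarantees under assumptions on the value distributions.

We assume that utility functions are known, and we do not address running time or optimize constants. Our tickets are individually rational in expectation; for prudent buyers they can be made so ex post (Lemma 3.3). Our lower bounds apply to the simple mechanisms defined here. Whether a richer sequential format gives a constant for many buyers with arbitrary utilities remains open, as does the case of private risk attitudes.

## 2 Preliminaries

We describe one buyer here and add indices for many buyers in Section 4.

### 2.1 Valuations and utilities

The buyer's type is $x=(x_1,\dots,x_m)$, with independent, finitely supported coordinates. Her valuation $v$ is *subadditive over independent items* [RW18]: it is monotone and subadditive, $v(\emptyset)=0$, and $v(S)$ depends only on $(x_j)_{j\in S}$. Write $v_j=v(\{j\})$.

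Her utility for receiving $S$ and paying $p$ is $u(v(S)-p)$. The function $u:\mathbb R\to\mathbb R$ is concave and nondecreasing, with $u(0)=0$ and $u(z)>0$ for $z>0$. The seller's utility for revenue is $\varphi:[0,\infty)\to[0,\infty)$, which is continuous, concave and nondecreasing, with $\varphi(0)=0$. We assume $\varphi\not\equiv0$.

Both $f=u$ and $f=\varphi$ are subadditive on $[0,\infty)$, and satisfy $f(cz)\le cf(z)$ for $c\ge1$ and $z\ge0$. Also, $u(-y)\le -y\,u(a)/a$ for $y\ge0$ and $a>0$.

A mechanism gives each type a finitely supported lottery over pairs $(S,p)$ with $p\ge0$. It must be incentive compatible (IC): each type maximizes expected utility with her own lottery. It must also be individually rational (IR): that expected utility is nonnegative. By Jensen's inequality, IR implies $\mathbb E[p]\le\mathbb E[v(S)]$ for each type. A buyer facing a menu may decline all of it, and she breaks ties as the seller prescribes.

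### 2.2 Notation

- $\mathrm{OPT}$ is the supremum of $\mathbb E[\varphi(p)]$ over all mechanisms.
- $\mathrm{Bun}=\max_z\varphi(z)\Pr[v([m])\ge z]$ is the value of the best price for the grand bundle.
- $\mathrm{Tic}$ is the supremum of $\mathbb E[\varphi(p)]$ over menus of tickets. Different tickets may concern different items, and the buyer takes at most one.
- For a menu $M$ of tickets for one item, $M(\theta)$ is the expectation of $\varphi(p)$ when the buyer's value for that item is $\theta$.

For $0<a\le a'$ and $p\ge0$, define the *rent*
$$\Delta_{a,a'}(p)=\frac{u(a'-p)}{u(a')}-\frac{u(a-p)}{u(a)}.$$

**Lemma 2.1.** *Let $0<a\le a'$.*

1. *For $\delta\ge0$, the function $z\mapsto u(z+\delta)/u(a')-u(z)/u(a)$ is nonincreasing.*
2. *$\Delta_{a,a'}(p)$ is nonnegative, is nondecreasing in $p$ and in $a'$, and is at most $1$ if $p\le a$.*
3. *For $0\le\eta\le2$, we have $\Delta_{a,a'}(\eta a/4)\le\frac\eta2\ln\frac{u(a)}{u(a/2)}$.*

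*Proof.* The increments of $u(\cdot+\delta)$ are nonnegative and at most those of $u$. Since $u(a')\ge u(a)$, this proves (1). Taking $\delta=a'-a$ shows that $\Delta_{a,a'}$ is nondecreasing, and it vanishes at $0$. Monotonicity in $a'$ follows from $\Delta_{a,a''}=\Delta_{a,a'}+\Delta_{a',a''}$.

Finally, $\Delta_{a,a'}(p)\le1-u(a-p)/u(a)$, which is at most $1$ for $p\le a$. This bound is convex in $p$ and vanishes at $0$. At $p=\eta a/4$ it is therefore at most $\frac\eta2\big(1-\frac{u(a/2)}{u(a)}\big)$, which gives (3). ∎

We use the following consequence of Schechtman's inequality.

**Lemma 2.2** ([Sch99]; in this form, [RW18]). *Suppose $v$ is subadditive over independent items and every $v_j$ is always at most $c$. If $\mu$ is a median of $v([m])$, then $\mathbb E[v([m])]\le3\mu+4c/\ln2\le3\mu+6c$.*

## 3 Main Result: A Constant-Factor Approximation under Arbitrary Risk Aversion

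**Theorem 3.1.** *For one buyer, and for all $u$ and $\varphi$ as above,*
$$\mathrm{OPT}\le106\,\mathrm{Bun}+1336\,\mathrm{Tic}.$$

**Proof outline.** Section 3.1 builds ticket menus from price schedules of bounded rent. Section 3.2 extracts such schedules from an arbitrary mechanism. Section 3.3 applies this to the tail, and Section 3.4 bounds the core.

### 3.1 From Rents to Tickets

A *rung* is a pair $(a,Z)$, where $a>0$ and $Z$ is a finitely supported random price in $[0,a/2]$. A *chain* is a sequence of rungs with $a_1<\dots<a_s$. Its rent is $\sum_{i<s}\mathbb E\,\Delta_{a_i,a_{i+1}}(Z_i)$. The next proof uses longest paths, in the manner of Rochet [Roc87].

**Lemma 3.2** ("Ladder"). *Suppose every chain in a finite family of rungs has rent at most $\Lambda$, where $\Lambda\ge1$. Then there is a one-item ticket menu $M$ such that*
$$M(\theta)\ge\frac{\mathbb E\,\varphi(Z)}{2\Lambda+3}\quad\text{for every rung }(a,Z)\text{ and every }\theta\ge a.$$
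*Each of its prices is $0$ or a possible value of some $Z$.*

*Proof.* Discard dominated rungs, so that $a_\ell$ and $\mathbb E\,\varphi(Z_\ell)$ both increase strictly over $\ell=1,\dots,L$. Let $H_\ell$ be the largest rent of a chain ending at rung $\ell$. Set $H_{L+1}=\Lambda+1$ and $a_{L+1}=\infty$. The sequence $H$ is nondecreasing. Put
$$e_\ell=1+H_\ell+H_{\ell+1}-\frac{\mathbb E\,u(a_\ell-Z_\ell)}{u(a_\ell)}\in[0,2\Lambda+2].$$
With probability $1/(2\Lambda+3)$, ticket $\ell$ sells the item at price $Z_\ell$. With probability $e_\ell/(2\Lambda+3)$, it gives the item away. Otherwise it does nothing.

For $\theta\ge a_k$, the utility of ticket $k$ is $u(\theta)/(2\Lambda+3)$ times
$$1+H_k+H_{k+1}+\mathbb E\,\Delta_{a_k,\theta}(Z_k).\tag{1}$$
Let $a_\ell\le\theta<a_{\ell+1}$ and $k<\ell$. By Lemma 2.1(2) and the definition of $H$, the last term of (1) is at most $H_{\ell+1}-H_k$. So (1) is at most $1+H_\ell+H_{\ell+1}$. For ticket $\ell$, expression (1) is at least this positive number. Hence the buyer is willing to choose a ticket of index at least $\ell$. ∎

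Call $u$ *prudent* if it has a convex derivative on $(0,\infty)$. Linear, CARA, power and logarithmic utilities are prudent. For these, random prices are unnecessary.

**Lemma 3.3.** *If $u$ is prudent, Lemma 3.2 holds with $15\Lambda$ in place of $2\Lambda+3$, using tickets that each have a single price of the form $\mathbb E[Z]/\Lambda$.*

*Proof.* Prudence makes $\Delta_{a,a'}$ convex on $[0,a/2]$. Replace each $Z$ by $\pi=\mathbb E[Z]/\Lambda$. Every chain now has rent at most $1$, and $\varphi(\pi)\ge\mathbb E\,\varphi(Z)/\Lambda$. Discard rungs so that $a_\ell$ and $\pi_\ell$ both increase strictly.

Ticket $\ell$ sells at price $\pi_\ell$ with probability $q_\ell$, where $q_L=1$ and $q_{\ell-1}u(a_\ell-\pi_{\ell-1})=q_\ell\, u(a_\ell-\pi_\ell)$. Write $r_a(p)=u(a-p)/u(a)$, which is nondecreasing in $a$ by Lemma 2.1(2). It follows that every $\theta\ge a_\ell$ weakly prefers ticket $\ell$ to ticket $\ell-1$. Since $r_{a_\ell}(\pi_\ell)\ge1/2$,
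$$q_1=\frac{r_{a_L}(\pi_L)}{r_{a_1}(\pi_1)}\prod_{\ell<L}\frac{r_{a_\ell}(\pi_\ell)}{r_{a_{\ell+1}}(\pi_\ell)}\ge\frac12\prod_{\ell<L}\frac1{1+2\Delta_{a_\ell,a_{\ell+1}}(\pi_\ell)}\ge\frac{e^{-2}}2>\frac1{15}.$$
All $q_\ell$ are at least $q_1$, and the claim follows. ∎

No buyer takes a single-price ticket that is priced above her value. Every ticket in our upper bounds is a posted price or comes from Lemma 3.2. So for prudent buyers, Theorems 3.1 and 4.2 hold with ex post IR mechanisms, with larger constants.

### 3.2 A Marginal Mechanism under Risk Aversion

**Lemma 3.4.** *Fix an item $j$, a number $B>0$, and finitely many types $x$. Each type has a valuation $v_x$ and a number $\theta_x>0$, and:*

- *if $j\in S$, then $\theta_x\le v_x(S)\le\theta_x+B$;*
- *if $j\notin S$, then $v_x(S)\in[0,B]$ is the same for all $x$.*

*For any IC and IR lotteries for these types, there are one-item ticket menus $M_1,M_2$ such that the payment of every type $x$ satisfies*
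$$\mathbb E\,\varphi(p)\le6\varphi(B)+100\,M_1(\theta_x)+568\,M_2(\theta_x).$$

*Proof.* Let $\beta=2B$, and let $a_x$ be $\theta_x$ rounded down to a multiple of $B$. Then $a_x\le v_x(S)\le a_x+\beta$ whenever $j\in S$. A type with $a_x<\beta$ has $\mathbb E[p]\le2\beta$, so $\mathbb E\,\varphi(p)\le4\varphi(B)$. From now on, consider only types with $a_x\ge\beta$.

For such a type, with $a=a_x$ and $(S,p)$ drawn from her lottery, define
$$W=\frac{\mathbb E\,u(v_x(S)-p)}{u(a)},\qquad Z=\mathbf 1[j\in S]\min\{p,a/2\},\qquad Y=(p-v_x(S))^+,\qquad\eta=\frac{\mathbb E[Y]}a.$$
Her realized utility is at most $2u(a)$, and it is at most $-Yu(a)/a$ when $Y>0$. Thus $0\le W\le2-\eta$, so $W,\eta\in[0,2]$. Also $p\le Y+\beta+2Z$, which gives
$$\mathbb E\,\varphi(p)\le\varphi(\mathbb E[Y])+\varphi(\beta)+2\,\mathbb E\,\varphi(Z).\tag{2}$$

*Comparing two types.* Let $x'$ be a type with $a'\ge a+\beta$, and put
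$$\varepsilon=\frac{2\beta}a+u(\beta)\Big(\frac1{u(a)}-\frac1{u(a')}\Big).$$
We claim that
$$W'-W+\varepsilon\ \ge\ \max\Big\{\mathbb E\,\Delta_{a,a'}(Z),\ \eta\Big(1-\frac{u(a)}{u(a')}\Big)\Big\}.\tag{3}$$

For an outcome $(S,p)$ of the lottery of $x$, let $z=v_x(S)-p$ and $z'=v_{x'}(S)-p$. Note that $z'\ge z$. Let $G=u(z')/u(a')-u(z)/u(a)$. Since $x'$ may report $x$, we have $W'-W\ge\mathbb E[G]$.

Suppose $j\in S$. Then $z'\ge z+(a'-a-\beta)$ and $z\le a+\beta-Z$. By Lemma 2.1(1),
$$G\ge\frac{u(a'-Z)}{u(a')}-\frac{u(a-Z+\beta)}{u(a)}\ge\Delta_{a,a'}(Z)-\frac{2\beta}a.$$
The last step uses $a-Z\ge a/2$, which gives $u(a-Z+\beta)\le(1+2\beta/a)\,u(a-Z)$.

Suppose $j\notin S$. Then $Z=0$ and $z'=z\le\beta$, so $G\ge-u(\beta)(1/u(a)-1/u(a'))$.

In both cases $G\ge\Delta_{a,a'}(Z)-\varepsilon\ge-\varepsilon$. If moreover $Y>0$, then $z'\ge z=-Y$, so
$$G\ge-u(-Y)\Big(\frac1{u(a)}-\frac1{u(a')}\Big)\ge\frac Ya\Big(1-\frac{u(a)}{u(a')}\Big).$$
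Taking expectations proves (3).

Now take any sequence of types with $a_{i+1}\ge a_i+\beta$. The differences $W'-W$ telescope to at most $2$. The second terms of $\varepsilon$ telescope to at most $u(\beta)/u(a_1)\le1$. Hence
$$\text{the right sides of (3), over consecutive pairs, sum to at most }3+\sum_i2\beta/a_i.\tag{4}$$

*The menu $M_1$.* For each integer $\ell\ge0$, among the types with $\mathbb E\,\varphi(Z)>2^\ell\varphi(\beta)$, pick one with the least $a$, if there is any. Use its pair $(a,Z)$ as a rung. Since $\varphi(a/2)>2^\ell\varphi(\beta)\ge\varphi(2^\ell\beta)$, we have $a>2^{\ell+1}\beta$. So $\sum2\beta/a\le2$ over all rungs.

In a chain of these rungs, $a_{i+1}\ge a_i+B$, and thus $a_{i+2}\ge a_i+\beta$. Bound the last term of its rent by $1$, and every other term by $\mathbb E\,\Delta_{a_i,a_{i+2}}(Z_i)$. Applying (4) to the even and the odd indices shows that the rent is at most $1+2\cdot5=11$.

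Lemma 3.2 now gives a menu $M_1$, with $2\Lambda+3=25$. A type with $2^\ell\varphi(\beta)<\mathbb E\,\varphi(Z)\le2^{\ell+1}\varphi(\beta)$ has $\theta_x$ at least the threshold of rung $\ell$. So every type satisfies
$$\mathbb E\,\varphi(Z)\le\varphi(\beta)+50\,M_1(\theta_x).\tag{5}$$

*The menu $M_2$.* Let $b_k=2^k\beta$ for $k\ge0$. For each interval $[b_k,2b_k)$ that contains some $a_x$, pick a type in it with the largest $\eta$. Call its parameters $a_k$ and $\eta_k$, and use the rung $(b_k,\eta_kb_k/4)$.

Group the indices $k$ by $s=\lfloor\log_2u(a_k)\rfloor$. Let $\eta_s^*$ be the largest $\eta_k$ in group $s$, and consider the types attaining these maxima in the groups of one parity. For consecutive ones, $u(a')>2u(a)$, and hence $a'>2a\ge a+\beta$. So $\sum2\beta/a\le4$ along this sequence, and by (4) all but the last of their $\eta$'s sum to at most $14$. The last is at most $2$. Adding the two parities gives $\sum_s\eta_s^*\le32$.

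In group $s$ we have $u(b_k)<2^{s+1}$ and $u(b_k/2)\ge u(a_k)/4\ge2^{s-2}$. The intervals $[b_k/2,b_k]$ do not overlap, so the numbers $\ln(u(b_k)/u(b_k/2))$ in the group sum to at most $\ln8$. By Lemma 2.1(3), every chain has rent at most $16\ln8<34$.

Lemma 3.2 gives a menu $M_2$, with $2\Lambda+3=71$. A type with $a_x\in[b_k,2b_k)$ has $\mathbb E[Y]\le2\eta_kb_k$. Therefore
$$\varphi(\mathbb E[Y])\le8\,\varphi(\eta_kb_k/4)\le568\,M_2(\theta_x).\tag{6}$$
Combining (2), (5), (6) and $\varphi(\beta)\le2\varphi(B)$ proves the lemma. ∎

### 3.3 Tail

Fix $t\ge0$. Item $j$ is in the *tail* if $v_j>t$, and the other items form the *core* $C$. Let $T_j(t)$ be the supremum of $\mathbb E[M(v_j)\mathbf 1[v_j>t]]$ over ticket menus $M$ for item $j$ in which all prices are at least $t$.

**Proposition 3.5.** *Every mechanism satisfies*
$$\mathbb E\big[\varphi(p)\,\mathbf 1[C\ne[m]]\big]\le668\sum_jT_j(t)+6\Big(\sum_j\Pr[v_j>t]\Big)\Big(\varphi(t)+\varphi(\mathbb E\,v(C))+\mathrm{Bun}\Big).$$

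*Proof.* As in [CDW16], call the most valuable tail item the *favorite*, breaking ties by index. Fix $j$ and $x_{-j}$. Apply Lemma 3.4 to the types for which $j$ is the favorite, with
$$\theta=v_j-t,\qquad B=t+v([m]\setminus\{j\}).$$
Its hypotheses hold by monotonicity and subadditivity, and because $v(S)$ does not depend on $x_j$ when $j\notin S$. If $B=0$, take a small positive $B$ and let it tend to zero.

Add $t$ to every price in $M_1$ and $M_2$. A buyer with value $v_j$ ranks the new tickets as one with value $\theta$ ranks the old ones. Averaging over $x_j$ and then over $x_{-j}$, the two menu terms contribute at most $668\,T_j(t)$.

It remains to bound the terms $6\varphi(B)$. We have
$$\varphi(B)\le\varphi(t)+\varphi(v(C\setminus\{j\}))+\sum_{k\notin C,\ k\ne j}\varphi(v_k).$$
The favorite is in the tail, and $v(C\setminus\{j\})$ is independent of $x_j$. So the first two terms contribute at most $\Pr[v_j>t]\,(\varphi(t)+\varphi(\mathbb E\,v(C)))$ for each $j$.

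The last term counts the tail items other than the favorite. Given $v_k=z>t$, item $k$ is counted only if some other item is worth at least $z$. By independence, this has probability at most $\Pr[v([m])\ge z]$. Item $k$ thus contributes at most $\Pr[v_k>t]\cdot\mathrm{Bun}$. ∎

### 3.4 Core

Let $t$ be the least nonnegative number with $\Pr[\max_jv_j>t]\le1/2$. Then $\sum_j\Pr[v_j>t]\le\ln2$ and $\Pr[\max_jv_j\ge t]\ge1/2$. In particular, $\varphi(t)\le2\,\mathrm{Bun}$.

**Proposition 3.6.** $\varphi(\mathbb E\,v(C))\le18\,\mathrm{Bun}$.

*Proof.* The valuation $S\mapsto v(S\cap C)$ is subadditive over independent items, with item values at most $t$. A median $\mu$ of $v(C)$ satisfies $\varphi(\mu)\le2\,\mathrm{Bun}$. By Lemma 2.2, $\varphi(\mathbb E\,v(C))\le3\varphi(\mu)+6\varphi(t)\le18\,\mathrm{Bun}$. ∎

*Proof of Theorem 3.1.* Offer the union of menus that nearly attain the $T_j(t)$. A ticket for a core item has nonpositive utility. So when $j$ is the only tail item, the buyer chooses as if she saw only the menu for $j$. Whatever $x_j$ is, all other items are in the core with probability at least $1/2$. Hence $\sum_jT_j(t)\le2\,\mathrm{Tic}$.

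By IR and Jensen's inequality, the types with an empty tail contribute at most $\varphi(\mathbb E\,v(C))$. Propositions 3.5 and 3.6 now give
$$\mathrm{OPT}\le(18+126\ln2)\,\mathrm{Bun}+1336\,\mathrm{Tic}.\qquad∎$$

## 4 Simple Mechanisms for Many Buyers

### 4.1 Notation and statement

There are now $n$ independent buyers. Buyer $i$ has type $(x_{ij})_j$, valuation $v_i$, item values $v_{ij}$ and utility $u_i$. The benchmark $\mathrm{OPT}$ is the supremum of $\mathbb E\,\varphi(\sum_ip_i)$ over Bayesian IC, interim IR mechanisms with nonnegative payments. Averaging over the other buyers gives each buyer lotteries that are IC and IR in the sense of Section 2.

A *flat-price menu* offers any one bundle from a list, all at the same price. A *simple mechanism* approaches buyers $1,\dots,n$ in turn. Each is offered a ticket menu or a flat-price menu over the unsold items, chosen using the history and the seller's coins. Choosing honestly maximizes a buyer's expected utility whatever the others do. Let $\mathrm{Seq}$ be the supremum of the seller's expected utility over simple mechanisms.

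**Definition 4.1.** Let $u'$ denote the left derivative. A utility $u$ is *$\kappa$-tame* if, for some $\Gamma>0$,
$$u'(z-\Gamma)\le2u'(z)\ \text{ for all }z\le\Gamma,\qquad\text{and}\qquad\sup u\le\kappa\,u(\Gamma).$$

Capacitated utilities are $1$-tame. CARA utilities are $2$-tame, with $\Gamma=(\ln2)/A$. A risk-neutral buyer is equivalent to a capacitated one whose capacity exceeds all her values. Below, $\kappa$ is such that every $u_i$ is $\kappa$-tame, and $\kappa=\infty$ if there is no such number.

**Theorem 4.2.** *For all $\varphi,u_1,\dots,u_n$,*
$$\mathrm{OPT}\le O\big(1+\log\min\{n,m,\kappa\}\big)\cdot\mathrm{Seq}.$$

### 4.2 Proof outline

1. We choose a revenue level $R$ that simple mechanisms rarely reach.
2. We handle buyers with an item value above $R$ using Section 3. This removes $\varphi$ from the problem. A similar separation of very large prices appears in [BCK12].
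3. We split the remaining values using one threshold per buyer and one per item, in the spirit of [CZ17].
4. We show that the welfare below the thresholds is $O(R)$.
5. We bound the payments of the remaining types.

Fix any feasible mechanism for the rest of the section.

#### Step 1: The revenue scale

If $\mathrm{Seq}=0$, all values vanish. If $\varphi<10\,\mathrm{Seq}$ everywhere, the theorem is immediate. Otherwise choose $R>0$ with $\varphi(R)=10\,\mathrm{Seq}$. Every simple mechanism then earns $R$ or more with probability at most $1/10$. Offering the grand bundle at price $R$ to each buyer in turn shows that
$$\Pr[\max_iv_i([m])\ge R]\le\tfrac1{10},\qquad\text{and hence}\qquad\sum_{i,j}\Pr[v_{ij}\ge R]\le\ln\tfrac{10}9<\tfrac18.\tag{7}$$

**Lemma 4.3.** *A simple mechanism whose prices are all at most $R$ has expected revenue at most $3R$.*

*Proof.* Let $A\le nR$ be the supremum of the expected revenue of such mechanisms. Stop one of them when its revenue first reaches $R$. It has then earned less than $2R$, and what remains is a mechanism of the same kind. Stopping occurs with probability at most $1/10$, so $A\le2R+A/10$. ∎

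#### Step 2: Large types

Call a type of buyer $i$ *large* if $v_{ij}>R$ for some $j$, and *small* otherwise.

**Lemma 4.4.** $\sum_i\mathbb E[\varphi(p_i)\mathbf 1[i\text{ is large}]]=O(\mathrm{Seq})$.

*Proof.* Apply Proposition 3.5 to each buyer with $t=R$, and write $T_{ij}$ for her $T_j(R)$. Her $\mathrm{Bun}$ is at most $\mathrm{Seq}$. By (7) and Lemma 2.2, her core has expected value at most $9R$. So by (7), the second terms of the proposition total $O(\mathrm{Seq})$.

For the first terms, offer each buyer her menus for all unsold items. Whatever $x_{ij}$ is, no other buyer-item pair has value above $R$ with probability at least $9/10$. As in the proof of Theorem 3.1, this gives $\sum_{i,j}T_{ij}\le\frac{10}9\mathrm{Seq}$. ∎

Let $X=\sum_i\mathbb E[p_i\mathbf 1[i\text{ is small}]]$. By subadditivity and concavity of $\varphi$, the mechanism's value is at most
$$\varphi(X)+O(\mathrm{Seq})\le O(1+X/R)\cdot\mathrm{Seq}.$$
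It remains to bound $X/R$.

#### Step 3: Thresholds

Append to each $x_{ij}$ an independent label, uniform on eight symbols, that does not affect values. Labels serve only to break ties, and the seller can draw them herself.

An *atom* is a triple $(i,j,\xi)$, where $\xi$ is a possible value of $x_{ij}$. Its mass is $\Pr[x_{ij}=\xi]\le1/8$. Process the atoms in nonincreasing order of $v_{ij}$. *Mark* an atom if the marked mass of buyer $i$ and the marked mass of item $j$ are both still below $1/8$.

Let $c_i$ be the value of the atom that brings buyer $i$'s marked mass to at least $1/8$, or $0$ if there is none. Define $d_j$ likewise for item $j$, and let $t_{ij}=\max\{c_i,d_j\}$. Then:

- each buyer and each item has marked mass below $1/4$;
- marked atoms have $v_{ij}\ge t_{ij}$, and unmarked atoms have $v_{ij}\le t_{ij}$;
- $t_{ij}<R$, by (7).

We say that the pair $ij$ is marked if its realized atom is. Let $C_i$ be the set of buyer $i$'s unmarked items. Her *favorite* is now her most valuable marked item, with ties broken by index.

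**Lemma 4.5.** *For each pair $ij$, take a ticket menu for item $j$ with prices in $[t_{ij},R]$. Let $P_{ij}(v_{ij})$ be buyer $i$'s expected payment when she faces it alone. Then*
$$\sum_{i,j}\mathbb E\big[P_{ij}(v_{ij})\mathbf 1[ij\text{ marked}]\big]\le6R.$$

*Proof.* Offer each buyer her menus for all unsold items. Tickets for unmarked items have nonpositive utility, and we prescribe that they are declined. Whatever $x_{ij}$ is, with probability at least $1/2$ no other pair involving $i$ or $j$ is marked. In that event, if $ij$ is marked, item $j$ is available and buyer $i$ pays $P_{ij}(v_{ij})$ in expectation. Now apply Lemma 4.3. ∎

Posted prices are tickets. Posting the prices $t_{ij}$ gives
$$\sum_{i,j}t_{ij}\Pr[ij\text{ marked}]\le6R,\qquad\text{so}\qquad\sum_ic_i\le48R,\quad\sum_jd_j\le48R.\tag{8}$$
Posting $\max\{z_i,t_{ij}\}$, for any $z_1,\dots,z_n\in[0,R]$, gives
$$\sum_iz_i\sum_j\Pr[ij\text{ marked},\ v_{ij}\ge z_i]\le6R.\tag{9}$$

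A marked item of value $z$ fails to be the favorite only if another marked item is worth at least $z$. Choose each $z_i$ to maximize buyer $i$'s term in (9). By independence, and since her marked mass is below $1/4$,
$$\sum_i\mathbb E\Big[\mathbf 1[i\text{ is small}]\sum_{k\notin C_i,\ k\text{ not the favorite}}v_{ik}\Big]\le\frac{6R}4.\tag{10}$$

#### Step 4: The welfare below the thresholds

We need the prophet inequality of Correa and Cristi in an ex ante form. We include their argument, which proves this form as well.

**Lemma 4.6** ([CC23]). *Let buyers have independent, finitely supported types. Each type determines a monotone subadditive valuation $w_i$ and a set $X_i$, and $\sum_i\Pr[j\in X_i]\le1$ for every $j$. For every $\epsilon>0$, some online rule that sees the types in order allocates disjoint sets $A_i$ with*
$$\sum_i\mathbb E\,w_i(A_i)\ge\tfrac16\sum_i\mathbb E\,w_i(X_i)-\epsilon mn.$$

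*Proof.* Let each type draw a random score vector $b_i\in\{0,\epsilon,2\epsilon,\dots,N\epsilon\}^m$, where $(N-1)\epsilon$ exceeds all values. Let $h,h',h''$ be independent copies of the coordinatewise maximum of a fresh profile of scores. By Kakutani's theorem, we may choose the score distributions so that each type's scores maximize
$$\mathbb E\,w_i(\{j:b_{ij}>\max(h_j,h'_j)\})-\sum_jb_{ij}.$$
Zero scores have payoff $0$, so no score in use equals $N\epsilon$. A type can therefore deviate to $h''_j+\epsilon$ on $X_i$ and $0$ elsewhere. By symmetry of $h,h',h''$ and subadditivity, this has payoff at least $w_i(X_i)/3-\sum_{j\in X_i}\mathbb E[h_j]-\epsilon m$.

Take expectations and sum over $i$. The constraint on the $X_i$ and the bound $\mathbb E[h_j]\le\sum_i\mathbb E[b_{ij}]$ give
$$\sum_i\mathbb E\,w_i(\{j:b_{ij}>\max(h_j,h'_j)\})\ge\tfrac13\sum_i\mathbb E\,w_i(X_i)-\epsilon mn.$$

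The online rule draws $h$ and gives buyer $i$ every remaining item with $b_{ij}>h_j$. For fixed $i$, realize $h'$ using the actual scores of the earlier buyers and fresh scores for the others. Then $A_i\supseteq\{j:b_{ij}>h_j\ge h'_j\}$. By symmetry of $h,h'$ and subadditivity, this set is worth at least half of the $i$th term on the left, in expectation. ∎

A *plan* for buyer $i$ consists of a price $\pi_i\in[0,R]$ and a type-dependent set $X_i$, with $v_i(X_i)\ge\pi_i$ whenever $X_i\ne\emptyset$. Let $F$ be the maximum of $\sum_i\mathbb E[\pi_i\mathbf 1[X_i\ne\emptyset]]$ over random plans, drawn independently of each other and of the types, subject to $\sum_i\Pr[j\in X_i]\le1$ for all $j$. Only the largest admissible price matters for each map $X_i$, so this is a finite linear program.

**Lemma 4.7.** $F=O(R)$.

*Proof.* Assume $F>0$. Treat each plan as part of the buyer's type, and let $w_i(S)=\min\{\pi_i,v_i(S\cap X_i)\}$. Lemma 4.6 gives an online rule with $\sum_i\mathbb E\,w_i(A_i)\ge F/8$.

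Let $\sigma_i=\pi_i/16$. We have $w_i(A_i)\le w_i(X_i)/16+\pi_i\mathbf 1[v_i(A_i)\ge\sigma_i]$. Hence, for some fixed realization of the plans,
$$\mathbb E\sum_i\sigma_i\mathbf 1[v_i(A_i)\ge\sigma_i]\ge F/256.$$

We convert this into revenue using opportunity costs; compare [BHKKO24]. Let $\Psi_i(Q)$ be the best online value of the last objective for buyers $i,\dots,n$ and items $Q$. Let $V_i(Q)$ be the best expected revenue from the same buyers and items, using flat-price menus at the prices $\sigma_i,\dots,\sigma_n$. The function $V_i$ is monotone in $Q$.

Offer buyer $i$ all sets $S\subseteq Q$ with $V_{i+1}(Q)-V_{i+1}(Q\setminus S)\le\sigma_i/2$. Her payment plus the future revenue is always at least $V_{i+1}(Q)$, and it is at least $V_{i+1}(Q)+\sigma_i/2$ if she buys. She buys whenever some listed set is worth at least $\sigma_i$. So for every $A\subseteq Q$, listed or not, this total is at least
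$$V_{i+1}(Q\setminus A)+\tfrac12\sigma_i\mathbf 1[v_i(A)\ge\sigma_i].$$
Backward induction gives $V_i\ge\Psi_i/2$. By Lemma 4.3, $F/512\le3R$. ∎

**Proposition 4.8.** *For any type-dependent disjoint sets $S_i$, we have $\sum_i\mathbb E\,v_i(S_i\cap C_i)=O(R)$.*

*Proof.* Linear programming duality gives item prices $\rho\ge0$ with $\rho([m])+\sum_if_i=F$. Here $f_i\ge0$ is the maximum of $\mathbb E[\pi_i\mathbf 1[X_i\ne\emptyset]-\rho(X_i)]$ over plans. Put $\lambda_j=4\rho_j+d_j$, and define
$$g_i(T)=\max_{S\subseteq T\cap C_i}\big(v_i(S)-\lambda(S)\big).$$
The valuation $g_i$ is subadditive over independent items, with item values at most $c_i$. Let $\mu_i$ be a median of $g_i([m])$. By (7), $\mu_i<R$. We claim that $\mu_i\le\max\{c_i,4f_i\}$.

Suppose $\mu_i>c_i$. Take a type with $g_i([m])\ge\mu_i$, and a set $S$ attaining this maximum. Optimality of $S$ and subadditivity give $v_i(T)\ge\lambda(T)$ for every $T\subseteq S$. In particular, each $j\in S$ has $4\rho_j\le v_{ij}-d_j\le c_i<\mu_i$.

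If $4\rho(S)\le2\mu_i$, let $X_i=S$. Otherwise, add items of $S$ one at a time to obtain $X_i\subseteq S$ with $\mu_i\le4\rho(X_i)\le2\mu_i$. Either way, $v_i(X_i)\ge\mu_i$ and $\rho(X_i)\le\mu_i/2$. Give all other types the empty set. This plan has price $\mu_i$ and serves the buyer with probability at least $1/2$. So $f_i\ge\mu_i/4$, which proves the claim.

By Lemma 2.2, $\mathbb E\,g_i([m])\le12f_i+9c_i$. The welfare in question is at most
$$\lambda([m])+\sum_i\mathbb E\,g_i([m])\le12F+9\sum_ic_i+\sum_jd_j.$$
This is $O(R)$ by (8) and Lemma 4.7. ∎

#### Step 5: Payments of small types

**Lemma 4.9.** $X=O(1+\log\min\{n,m\})\cdot R$.

*Proof.* Let $N=\min\{n,m\}$. By IR and subadditivity, $X$ is at most the welfare in Proposition 4.8 plus the expected sum of the marked values that are at most $R$. The total marked mass is at most $N/4$. By (9), that expected sum is at most
$$\int_0^R\min\{N/4,\ 6R/z\}\,dz\le R/4+6R\ln N.\qquad∎$$

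**Lemma 4.10.** *If every buyer is $\kappa$-tame, then $X=O(1+\log\kappa)\cdot R$.*

*Proof.* Small types with no marked item pay $O(R)$ in total, by IR and Proposition 4.8.

For the other small types, fix $i$, the favorite $j$, and the coordinates $(x_{ik})_{k\ne j}$. Write $u=u_i$, $\theta=v_{ij}$ and $t=t_{ij}$. For an outcome $(S,p)$, let $b=v_i(S\setminus\{j\})$, which does not depend on $x_{ij}$. For a type, let $P=\mathbb E[p]$ and $\bar b=\mathbb E[b]$ under her own lottery.

Call the type *active* if $P>12(\bar b+t)$. Inactive types pay $O(R)$ in total, by Proposition 4.8, (8) and (10). For an active type, IR gives $P\le\theta+\bar b$. Hence $P\le2\theta$ and $\bar b+t\le\theta/11$. By Jensen's inequality, her normalized utility $W=\mathbb E\,u(v_i(S)-p)/u(\theta)$ lies in $[0,2]$.

Let $\Gamma$ be as in Definition 4.1. We claim that any two active types with $8\theta\le\theta'\le\Gamma$ satisfy
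$$W'-W\ge\frac P{8\theta}.\tag{11}$$
Let $s=u'(\Gamma)>0$. The slope of $u$ is at least $s$ below $\Gamma$, and at most $2s$ above $0$. In particular, $u(\theta)\le2s\theta$ and $u(\theta')\ge4u(\theta)$.

Take an outcome of the lower type's lottery, and let $z,z'$ be the surpluses that the two types get from it. Put $I=\mathbf 1[j\in S]$, $y=(p-b)^+$ and $h=u(I\theta)-u(I\theta-y)$. Then $h\ge s(p-b)$. Subadditivity gives $z\le I\theta+b-p$, so
$$u(I\theta)-u(z)\ge h-2sb.$$
Monotonicity gives $z'\ge(I\theta'-b)^+-y$. By concavity and then tameness,
$$u(I\theta')-u(z')\le2sb+\big(u(0)-u(-y)\big)\le2sb+2h.$$
Since $u(I\theta)/u(\theta)=u(I\theta')/u(\theta')$, these bounds yield
$$\frac{u(z')}{u(\theta')}-\frac{u(z)}{u(\theta)}\ge\frac{h-2sb}{u(\theta)}-\frac{2sb+2h}{4u(\theta)}\ge\frac{s\,(p/2-3b)}{u(\theta)}.$$
Taking expectations, and using IC and $\bar b\le P/12$, proves (11).

For each integer $k$ such that some active type has $\theta\in[2^k,2^{k+1})$, let $\eta_k\le2$ be the largest $P/\theta$ among those types. Use the rung $(a_k,\eta_ka_k/4)$, where $a_k=2^{k-1}$. Call $k$ *low* if $2^{k+1}\le\Gamma$.

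By (11), the low $\eta_k$ in each residue class modulo $4$ sum to at most $16+2$. All the low $\eta_k$ therefore sum to at most $72$. By Lemma 2.1(3), the low rungs add at most $36\ln2<25$ to the rent of any chain. The other rungs have $a_k/2>\Gamma/8$, so they add at most $\ln(\sup u/u(\Gamma/8))\le\ln(8\kappa)$.

Apply Lemma 3.2 with $\Lambda=25+\ln(8\kappa)$ and a linear seller utility, and add $t$ to all prices. The prices lie in $[t,R]$, because $t+a_k/2\le\theta\le R$ for an active type in interval $k$. Such a type has $\theta-t\ge a_k$ and $P\le4\eta_ka_k$. So she pays this menu at least $P/(16(2\Lambda+3))$ in expectation.

For each pair $ij$, keep the menu of the coordinates $(x_{ik})_{k\ne j}$ for which the expected payment of active types is largest. By Lemma 4.5, active types pay at most $96(2\Lambda+3)R$ in total. ∎

Theorem 4.2 follows from Step 2 and Lemmas 4.9 and 4.10.

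## 5 The Logarithmic Loss Is Necessary

**Theorem 5.1.** *Let the seller be risk neutral.*

1. *For infinitely many $n$, there is an instance with submodular buyers, $m=n+1$, and $\mathrm{OPT}=\Omega(\log n)\cdot\mathrm{Seq}$.*
2. *For arbitrarily large $\kappa$, there is an instance with $\kappa$-tame unit-demand buyers and $\mathrm{OPT}=\Omega(\log\kappa)\cdot\mathrm{Seq}$. In it, $m\le2n$ and $\log\kappa=\Omega(\log n/\log\log n)$.*

In both instances, each buyer has an *own item* that is worthless to everyone else. Her only private information is its value $\theta\in\{0,1,2,4,\dots\}$, and $\Pr[\theta=2^k]\le2^{-k}$. The other items are *prizes*, with weights $s_j\ge0$. Her value for $S$ is at most the weight $s(S)$ of the prizes in $S$, plus $\theta$ if $S$ contains her own item.

**Lemma 5.2.** *In such an instance, suppose $\Delta_{\theta,\theta'}(p)\ge p/(D\theta)$ for all $p\ge0$ and all possible values $0<\theta<\theta'$. Then $\mathrm{Seq}\le2\sum_js_j+(D+5)n$.*

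*Proof.* Consider a sale of $S$ at a flat price $\pi$. Either $\pi\le2s(S)$, or $\theta\ge\pi/2$. Sales of the second kind bring at most $\pi\Pr[\theta\ge\pi/2]\le4$ per buyer. A ticket for a prize earns at most the expected weight that it allocates.

It remains to consider the values $\theta$ that choose tickets for the buyer's own item. Let $P_\theta$ be the expected payment, and let $W_\theta\in[0,1]$ be the expected utility divided by $u(\theta)$. For $\theta<\theta'$, IC gives $W_{\theta'}-W_\theta\ge P_\theta/(D\theta)$. The largest such value has $P_\theta\le\theta$. So $\sum_\theta P_\theta/\theta\le D+1$, which bounds the revenue from these tickets. ∎

*Proof of Theorem 5.1(1).* Let $n=2^K$ with $K\ge1$. Let $u(z)=z$ for $z\ge0$ and $u(z)=n^3z$ for $z<0$. Let $\theta=2^k$ with probability $2^{-k}$ for $1\le k\le K$, and $\theta=1$ otherwise. There is one prize, worth $n$ to everyone. A buyer values the prize and her own item together at $n+1/\theta$.

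For $\theta'\ge2\theta$, the derivative of $\Delta_{\theta,\theta'}$ is at least $u'(\theta-p)(1/\theta-1/\theta')\ge1/(2\theta)$. Lemma 5.2 with $D=2$ gives $\mathrm{Seq}\le9n$.

Now give every buyer her own item, and give the prize to a uniformly random buyer. Charge everyone her reported value for what she receives. Truthful reporting has utility $0$. Under-reporting gains at most $n$, but with probability $1/n$ it overpays by at least $1/n$, at an expected utility cost of at least $n$. Over-reporting gains at most $1$ and costs at least $n^3/2$. So the mechanism is IC, and it earns at least $n\,\mathbb E[\theta]\ge nK$. ∎

*Proof of Theorem 5.1(2).* Let $L\ge3$, $K=2^L$, $N=LK$ and $n=2^N$. Let $u(z)=z$ for $z\le1$, let $u(z)=z^{1/L}$ on $[1,2^N]$, and let $u$ be constant afterwards. This utility is $2^K$-tame, with $\Gamma=1$. Let $\theta=2^k$ with probability $2^{-k-4}$ for $L\le k\le N$, and $\theta=0$ otherwise.

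For each level $\ell\in\{L,\dots,N\}$, partition the buyers into groups of size $2^\ell$. Each group has a prize worth $2^{\ell-L}$ to its members and nothing to others. There are at most $n$ prizes, and their total weight is at most $nN2^{-L}=nL$.

Let $\gamma=2^{1/L}$, and take positive possible values with $\theta'\ge2\theta$. For $0<p\le\theta/2$, the derivative of $\Delta_{\theta,\theta'}$ is at least
$$\frac1{L\theta}-\frac1{L(\theta'-p)}\ge\frac1{3L\theta}.$$
For $p>\theta$, it is at least $(1-1/\gamma)/u(\theta)\ge1/(2L\theta)$. In between, it is nonnegative. So Lemma 5.2 applies with $D=6L$, and $\mathrm{Seq}=O(nL)$.

Now offer each buyer one option for each level $\ell$. With probability $1/3$, the option sells her own item at price $2^{\ell-1}$. Otherwise it gives her the prize of her level-$\ell$ group for free.

For $\theta=2^k$, option $k$ has utility $(\gamma^{k-1}+\gamma^k)/3$, and no lower option has more. If $\theta\le2^{\ell-3}$, option $\ell$ has utility at most $-2^\ell/8+\frac23\,2^{\ell-L}<0$. So the value $2^k$ chooses a level in $\{k,k+1,k+2\}$, and the value $0$ declines. Each buyer therefore chooses level $\ell$ with probability at most $2^{-\ell-1}$.

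Execute a choice of level $\ell$ only if no other member of that group made the same choice. This holds with probability at least $1/2$. Cancel further choices at random, so that every choice is executed with probability exactly $1/2$. This halves all utilities and preserves incentives. The revenue is at least
$$n\sum_{k=L}^N2^{-k-4}\cdot\frac{2^{k-1}}6=\Omega(nLK).$$
The ratio is thus $\Omega(K)$, where $K=\log_2\kappa$ and $K\log_2K=\log_2n$. ∎

## References

- [BCK12] A. Bhalgat, T. Chakraborty, S. Khanna. Mechanism design for a risk averse seller. WINE 2012. Full version: Mechanism design and risk aversion, arXiv:1107.4722.
- [BHKKO24] K. Banihashem, M. Hajiaghayi, D. Kowalski, P. Krysta, J. Olkowski. Power of posted-price mechanisms for prophet inequalities. SODA 2024.
- [BILW20] M. Babaioff, N. Immorlica, B. Lucier, S. M. Weinberg. A simple and approximately optimal mechanism for an additive buyer. *J. ACM*, 2020.
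- [CC23] J. Correa, A. Cristi. A constant factor prophet inequality for online combinatorial auctions. STOC 2023.
- [CCW23] Y. Cai, Z. Chen, J. Wu. Simultaneous auctions are approximately revenue-optimal for subadditive bidders. FOCS 2023.
- [CDW16] Y. Cai, N. Devanur, S. M. Weinberg. A duality based unified approach to Bayesian mechanism design. STOC 2016.
- [CH13] Y. Cai, Z. Huang. Simple and nearly optimal multi-item auctions. SODA 2013.
- [CZ17] Y. Cai, M. Zhao. Simple mechanisms for subadditive buyers via duality. STOC 2017.
- [DKL20] P. Dütting, T. Kesselheim, B. Lucier. An $O(\log\log m)$ prophet inequality for subadditive combinatorial auctions. FOCS 2020.
- [FHH13] H. Fu, J. Hartline, D. Hoy. Prior-independent auctions for risk-averse agents. EC 2013.
- [FHL23] Y. Feng, J. Hartline, Y. Li. Simple mechanisms for non-linear agents. SODA 2023. Expanded version: arXiv:2003.00545.
- [HN17] S. Hart, N. Nisan. Approximate revenue maximization with multiple items. *J. Economic Theory*, 2017.
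- [LY13] X. Li, A. C.-C. Yao. On revenue maximization for selling multiple independently distributed items. *PNAS*, 2013.
- [Mat83] S. Matthews. Selling to risk averse buyers with unobservable tastes. *J. Economic Theory*, 1983.
- [MR84] E. Maskin, J. Riley. Optimal auctions with risk averse buyers. *Econometrica*, 1984.
- [Roc87] J.-C. Rochet. A necessary and sufficient condition for rationalizability in a quasi-linear context. *J. Mathematical Economics*, 1987.
- [RW18] A. Rubinstein, S. M. Weinberg. Simple mechanisms for a subadditive buyer and applications to revenue monotonicity. *ACM Trans. Economics and Computation*, 2018.
- [Sch99] G. Schechtman. Concentration, results and applications. Manuscript, 1999; in *Handbook of the Geometry of Banach Spaces*, vol. 2, 2003.
- [SY10] M. Sundararajan, Q. Yan. Robust mechanisms for risk-averse sellers. EC 2010.
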